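# Nonlinear stability and selection of Saffman–Taylor fingers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that spectrally stable Saffman–Taylor fingers are nonlinearly stable in the one-phase Hele-Shaw problem with surface tension. The initial interface need not be symmetric, and far behind the tip it may have a slightly different width and offset. The solution exists for all time, and its tip converges exponentially to a translate of the finger, so the dynamics restore the selected width and speed. With no spectral assumption, we show that every finger attracts an analytic manifold of data of finite codimension, and that an unstable eigenvalue causes nonlinear instability. The main obstacle is the lack of a spectral gap, since disturbances survive in the fluid left behind by the tip. We overcome it by adapting a method that Avery, Carter and de Rijk developed for pattern-forming fronts, which couples exponential decay at the core to slow relaxation in the wake.

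## 1 Introduction

When air is pushed into a channel of viscous fluid held between two close plates, a single long finger emerges and travels at constant speed [17]. This is a basic example of pattern selection. Without surface tension there is an explicit finger of every relative width $\Lambda\in(0,1)$, yet an experiment with given parameters produces only one width.

In the standard model, the fluid occupies a region $\Omega(t)$ of the channel $\{|y|<1\}$, with interface $\Gamma(t)$. Its velocity potential satisfies

$$\Delta\phi=0\ \text{ in }\Omega(t),\qquad \phi_y=0\ \text{ on }y=\pm1,\qquad \phi=\beta\kappa,\quad V_n=\partial_n\phi\ \text{ on }\Gamma(t). \tag{1.1}$$

Here $\beta>0$ measures surface tension, $\kappa$ is the curvature, positive at the tip, and $V_n$ is the normal velocity. We require that $\nabla\phi\to(1,0)$ as $x\to+\infty$, and that $\phi$ is bounded in the two *films* of fluid between the finger and the walls.

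**Existence of fingers.** Computations show that surface tension reduces the continuum of widths to a discrete set [14, 20]. Exponential asymptotics explain this for small $\beta$ [4, 11, 18]. Xie and Tanveer [21] rigorously reduced existence in that limit to the vanishing of a Stokes constant.

**Nonlinear stability and selection of fingers.** Numerical and asymptotic studies indicate that the narrowest branch of fingers is linearly stable and that the others are unstable [2, 13, 19]. These results concern steady states and their linearizations. They leave open whether nearby solutions of (1.1) exist globally and converge to the finger. To our knowledge, no such result is known for any finger.

**Main result (informal summary).** *Consider a smooth finger that approaches its asymptotic width exponentially, for any $\beta>0$.*

- *If it has no unstable or neutral mode besides translation, then it is nonlinearly stable. It also attracts, locally uniformly, initial fingers of all nearby widths.*
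- *In general it has only finitely many such modes, and the same conclusions hold on a manifold of data of finite codimension.*
- *If it has an unstable mode, then it is nonlinearly unstable.*

We take the finger as given. We do not prove spectral stability of any particular finger, and for that property we rely on the evidence cited above. The second assertion needs no spectral information.

### 1.1 Overview, challenges, and related work

**Global solutions of Hele-Shaw flows.** Local well-posedness with surface tension is classical [7]. Global results are available near circles [5], near translating or rising bubbles [8, 22], and near small periodic traveling waves [15]. In each case the interface is compact or periodic, and the linearization has a spectral gap modulo symmetries. A finger is an unbounded curve, far from any flat or circular one, and its essential spectrum reaches the origin.

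**Dynamics of perturbations to fingers.** The tip advances into the viscous fluid, which amplifies disturbances. At the same time, these are swept to the sides and left behind. This picture goes back to work on curved flames [23]; see also [2, 3]. In the films, a disturbance relaxes only through fourth-order diffusion. If the initial width is not the selected one, a step forms in each film and its height never decays. The nonlinearity is then marginal with respect to diffusive scaling. The equation is also quasilinear and nonlocal, so one must show that the films do not keep disturbing the tip.

**Relation to pattern-forming fronts.** Avery, Carter and de Rijk [1] met a similar structure for pushed fronts that leave a periodic pattern in their wake. We take three ideas from their work.

1. A far-field/core decomposition separates the core from the outgoing modes.
2. A weight that discounts the wake gives exponential decay. The weighted estimate closes when it is coupled to an unweighted one, in which all core terms become decaying sources.
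3. Marginal nonlinear terms cause no logarithmic loss when they are estimated in $L^2$.

Coupled weighted and unweighted estimates appeared earlier in [9, 16]. The additional ingredients here are a conformal parametrization that removes the translational mode, and maximal regularity estimates adapted to the films.

### 1.2 Notation

**Function spaces.** We write $\|\cdot\|$ for the norm of $L^2(\mathbb R)$ and $\langle f,g\rangle=\int fg\,ds$. The space $\mathcal B^k$ consists of all $g\in L^\infty$ with $g'\in H^{k-1}$, normed by $\|g\|_\infty+\|g'\|_{H^{k-1}}$.

**Exponential weights.** Fix a smooth $\rho$ with $\rho(s)=|s|$ for $|s|\ge1$, and set $\omega=\omega_\eta=e^{-\eta\rho}$. For a weight $\varpi$, the space $H^k_\varpi$ has norm $\|\varpi g\|_{H^k}$.

**Partition of unity.** We fix smooth functions $\chi_\pm$ with $\chi_++\chi_-=1$ and $\chi_\pm(s)=1$ for $\pm s\ge1$.

**Multipliers.** With $D=-i\partial_s$, let

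$$T=-i\tanh D,\qquad N=\partial_sT=D\tanh D,\qquad K=D\coth D .$$

For $g\in\mathcal B^k$ we have $Tg=-(D^{-1}\tanh D)g'\in H^k$. Let $p(s)=\operatorname{sech}(\pi s/2)$, and let $\mathcal UR$ be the primitive of $-KR$ with $\langle p,\mathcal UR\rangle=0$.

**Suppression of constants.** Constants implied by $\lesssim$ may depend on the finger and on fixed parameters, but not on time or on the perturbation.

### 1.3 Outline of paper

Section 2 states the results, and Section 3 reduces them to one linear and one nonlinear estimate. Sections 4 and 5 prove the former and Section 6 the latter. Section 7 completes the proofs, and Section 8 discusses open questions. Appendix A contains the weighted estimates.

## 2 Main result

### 2.1 Conformal formulation

We use the classical description of Hele-Shaw flow by conformal maps [10]. Let $S=\{0<\operatorname{Im}w<1\}$. A real function $g$ in $\mathcal B^1$ or $L^2$ is the real part, on $\mathbb R$, of a holomorphic function $G$ on $S$ that is real on $\operatorname{Im}w=1$. We call $G$ the *extension* of $g$. By Fourier transform,

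$$G|_{\mathbb R}=g+iTg,\qquad G(i)=\tfrac12\langle p,g\rangle .$$

Let $Z(\cdot,t)$ map $S$ conformally onto $\Omega(t)$. We send $\mathbb R$ to $\Gamma(t)$, the line $\operatorname{Im}w=1$ to the walls, and $w=i$ to $x=+\infty$. By reflection, $Z_w$ has a simple pole at $i$ with residue $-2/\pi$.

Write $Z_w=e^{\tau+i\theta}$ on $\mathbb R$, so that $\kappa=-e^{-\tau}\theta_s$. The function $\phi\circ Z$ is the sum of a Green's function with pole $i$ and the harmonic extension of $\beta\kappa$. Hence $V_n=e^{-\tau}(p-\beta N\kappa)$, with $n$ pointing into the fluid.

The quotient $\Psi=Z_t/Z_w$ is holomorphic, is real on $\operatorname{Im}w=1$, and vanishes at $i$. Its imaginary part on $\mathbb R$ is

$$R=e^{-\tau}V_n=e^{-2\tau}\big(p+\beta N(e^{-\tau}\theta_s)\big).\tag{2.1}$$

Since $-TK=\partial_s$, the derivative $\Psi_w$ is the extension of $-KR$. Thus (1.1) takes the form

$$Z_t=Z_w\Psi,\qquad \Psi|_{\mathbb R}=\mathcal UR+iR.\tag{2.2}$$

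Differentiating gives $(\log Z_w)_t=\Xi:=\Psi_w+\Psi Z_{ww}/Z_w$. The real part of this identity on $\mathbb R$ is

$$\tau_t=-KR+\tau_s\,\mathcal UR-\theta_sR.\tag{2.3}$$

**Hypothesis 1 (Finger profile).** *Equation (2.2) has a solution $Z^*(w)+ct$ with $c>0$. The map $Z^*$ is smooth and injective on $\overline S\setminus\{i\}$, with nonvanishing derivative, and $Z^*_w\to\mp(1-\Lambda)$ uniformly as $\operatorname{Re}w\to\pm\infty$, where $0<\Lambda<1$. For some $\eta_0\in(0,1]$, the functions $\tau_*-\log(1-\Lambda)$ and $\theta_*'$ are $O(e^{-\eta_0|s|})$, together with all their derivatives.*

We call functions with this decay *localized*. Conservation of area gives $c=1/\Lambda$. Put

$$\Gamma_*=Z^*(\mathbb R),\qquad a=e^{-\tau_*},\qquad a_\infty=(1-\Lambda)^{-1},\qquad \nu=ca_\infty .$$

Since $\Psi_*=c/Z^*_w$, we have $u_*:=\mathcal UR_*=ca\cos\theta_*$ and $R_*=-ca\sin\theta_*$. In particular, $R_*$ and $\chi_\pm(u_*\pm\nu)$ are localized. The number $\nu$ is the speed, in the variable $s$, at which the films recede from the tip.

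We describe nearby interfaces by a real shift $\psi$ and a real function $g$ with extension $G$:

$$Z(w,t)=Z^*(w)+ct+\psi(t)+\int_i^wZ^*_w\,(e^{G}-1)\,dw',\qquad \langle p,g\rangle=0.\tag{2.4}$$

The constraint says that $G(i)=0$, which fixes the width of the channel. If $g\to g_\pm$ as $s\to\pm\infty$, the films have limiting thicknesses $(1-\Lambda)e^{g_\pm}$.

Insert $\tau=\tau_*+g$ and $\theta=\theta_*+Tg$ into (2.1) and into the right side of (2.3). Call the results $R(g)$ and $F(g)$. Then (2.2) is equivalent to

$$g_t=F(g),\qquad \psi'=\tfrac1\pi\big\langle p,K(R(g)-R_*)\big\rangle .\tag{2.5}$$

Indeed, $\Xi$ is the extension of $F(g)$, so the first equation says that $(Z_t-Z_w\Psi)_w=0$. The second says that $Z_t-Z_w\Psi$ vanishes at $i$, because $(Z_w\Psi)(i)=-\frac2\pi\Psi_w(i)=\frac1\pi\langle p,KR\rangle$.

Moreover, $Z_{ww}/Z_w$ has residue $-1$ at $i$, so $\Xi(i)=0$. Therefore

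$$\langle p,F(g)\rangle=0\qquad\text{for all }g\in\mathcal B^3,\tag{2.6}$$

and the constraint is preserved. By a *solution* we mean $g\in L^2_{\rm loc}(\mathcal B^3)$ with $g_t\in L^2_{\rm loc}(L^2)$. Such a function is continuous in time with values in $\mathcal B^{3/2}$. We normalize $\psi(0)=0$.

### 2.2 Spectral stability assumption

Let $L=F'(0)$. Translations of the finger change only $\psi$, so they do not appear in the spectrum of $L$.

**Hypothesis 2 (Spectral stability).** *If $\operatorname{Re}\lambda\ge0$, the equation $Lg=\lambda g$ has no nonzero solution $g\in H^3\oplus\operatorname{span}\{\chi_-,\chi_+\}$ with $\langle p,g\rangle=0$.*

At $\lambda=0$, this says that the finger is a nondegenerate steady state, even when the film thicknesses are free to vary.

Let $d$ be the total algebraic multiplicity of the eigenvalues with $\operatorname{Re}\lambda\ge0$ of $L$ on $\{g\in L^2_\omega:\langle p,g\rangle=0\}$. Proposition 4.2 shows that, for small $\eta>0$, the number $d$ is finite and independent of $\eta$. It vanishes exactly when Hypothesis 2 holds.

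### 2.3 Statement of main result

We use two classes of data, indexed by a decay rate $\alpha$:

$$\mathcal D_0=\{g\in H^{3/2}\oplus\operatorname{span}\{\chi_-,\chi_+\}:\langle p,g\rangle=0\},\qquad \mathcal D_\alpha=\mathcal D_0\cap H^{3/2}\quad(0<\alpha<\tfrac18).$$

**Theorem 2.1 (Nonlinear stability of fingers).** *Assume Hypotheses 1 and 2. Fix $\alpha\in[0,\frac18)$ and $\varepsilon\in(0,\nu)$. There are $\delta,C,\mu_1>0$ such that the following hold for every $g_0\in\mathcal D_\alpha$ with $E_0:=\|g_0\|_{\mathcal D_\alpha}<\delta$, and all $t\ge0$.*

1. *(Global existence.) Equation (2.5) has a unique global solution with $g(0)=g_0$. The map (2.4) is injective, so it defines a solution of (1.1).*
2. *(Lyapunov stability.)* $\|g(t)\|_{\mathcal B^{3/2}}\le CE_0(1+t)^{-\alpha}$.
3. *(Asymptotic position.) There is $\psi_\infty\in\mathbb R$ with $|\psi_\infty|\le CE_0$ such that, in the Hausdorff distance,*
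$$\operatorname{dist}\big(\Gamma(t),\,\Gamma_*+ct+\psi_\infty\big)\le CE_0(1+t)^{-\alpha}.$$
4. *(Light cone estimate.)*
$$\sup_{|s|\le(\nu-\varepsilon)t}\big|Z(s,t)-Z^*(s)-ct-\psi_\infty\big|\le CE_0e^{-\mu_1t}.$$

The cone in (4) covers all but an arbitrarily small fraction of the distance traveled by the tip. Since $\mathcal D_0$ allows arbitrary limits $g_\pm$, we obtain the following.

**Corollary 2.2 (Selection of width and speed).** *Assume Hypotheses 1 and 2. For any two film thicknesses close to $1-\Lambda$, there is an open set of initial fingers with these thicknesses whose solutions converge, locally uniformly near the tip, to the finger of width $\Lambda$ and speed $1/\Lambda$.*

**Theorem 2.3 (Arbitrary fingers).** *Assume only Hypothesis 1.*

1. *For $\alpha$ and $\varepsilon$ as above, the conclusions of Theorem 2.1 hold for all $g_0$ in a local real-analytic submanifold of $\mathcal D_\alpha$ that contains $0$ and has codimension $d<\infty$.*
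2. *If $L$ has an eigenvalue with positive real part, there are $\delta>0$ and $\varphi\in C_c^\infty\cap\mathcal D_0$ such that, for every small $\epsilon>0$, the solution with datum $\epsilon\varphi$ leaves the ball $\|g\|_{\mathcal B^{3/2}}\le\delta$.*

## 3 Overview of techniques

**Far-field/core decomposition.** Write $r=R(g)-R_*=r^\flat+r^c$. With $f_g=e^{-g}Ng$, formula (2.1) gives

$$\begin{aligned}r^\flat&=\beta a_\infty^3e^{-2g}Nf_g,\\ r^c&=(e^{-2g}-1)R_*+\beta e^{-2g}\Big[a^2N\big(a\theta_*'(e^{-g}-1)\big)+a^2N\big((a-a_\infty)f_g\big)+a_\infty(a^2-a_\infty^2)Nf_g\Big].\end{aligned}\tag{3.1}$$

The term $r^\flat$ describes a flat film. Every term of $r^c$ contains a localized coefficient. A subscript $1$ will denote the part that is linear in $g$.

Let $M=\beta a_\infty^3KN^2$, whose symbol is $m(\xi)=\beta a_\infty^3\,\xi^3\tanh\xi$. Since $F(0)=0$, we have $F(g)=Lg+\mathcal N(g)$ with

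$$Lg=u_*g_s-Mg+L^cg,\qquad L^cg=-Kr_1^c+\tau_*'\,\mathcal Ur_1-\theta_*'r_1-R_*Ng,\tag{3.2}$$

$$\mathcal N(g)=(-K+\tau_*'\mathcal U-\theta_*')(r-r_1)+g_s\,\mathcal Ur-r\,Ng.\tag{3.3}$$

Cutting off to either film gives

$$(\lambda\pm\nu\partial_s+M)(\chi_\pm g)=\chi_\pm(\lambda-L)g+h_\pm(g),\tag{3.4}$$

where

$$h_\pm(g)=\chi_\pm L^cg+\chi_\pm(u_*\pm\nu)g_s\pm\nu\chi_\pm'g+[M,\chi_\pm]g .$$

Lemmas A.1 and A.2, applied term by term, show that for $0<\eta\le\eta_0/2$,

$$\|L^cg\|_{L^2_{1/\omega}}+\|h_\pm(g)\|_{L^2_{1/\omega}}\lesssim\|g\|_{H^3_\omega}.\tag{3.5}$$

Thus the coupling between core and films is controlled by the weighted norm alone.

**Norms for the iteration.** Let $\ell=(1+t)^{-1/4}$ be the inverse diffusive length, and set

$$|g|_t=\|g\|_\infty+\ell^{-1/2}\|g'\|+\ell^{-3/2}\|M^{1/2}g\|,\qquad [g]_t=\|Mg\|+\ell^{7/2}|g|_t .$$

At $t=0$, these are equivalent to the norms of $\mathcal B^{3/2}$ and $\mathcal B^3$. Put $\gamma=\frac14-2\alpha>0$. For a scalar function $h$ of time, define

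$$Q(h)^2=\sup_{t\ge0}\,(1+t)^{-\gamma}\int_0^t(1+t')\,h(t')^2\,dt' .$$

Let $\mathbb E=L^2(\mathbb R_+;H^3_\omega)\cap H^1(\mathbb R_+;L^2_\omega)$, which embeds in $C_b(\mathbb R_+;H^{3/2}_\omega)$. We define complex Banach spaces $X$ and $Y$ by the norms

$$\|g\|_X=\sup_{t\ge0}(1+t)^\alpha|g(t)|_t+Q(\|Mg\|)+\|e^{\mu t}g\|_{\mathbb E},\qquad \|f\|_Y=Q(\|f\|)+\|e^{\mu t}f\|_{L^2(\mathbb R_+;L^2_\omega)} .$$

Elements of $Y$ are also required to satisfy $\langle p,f\rangle=0$.

**Theorem 3.1 (Linear estimates).** *Fix $\alpha$ and $\varepsilon$. There are $\eta>0$, $\mu>\eta(\nu-\varepsilon)$, and a splitting $\mathcal D_\alpha=\mathcal D^s\oplus E$ with $\dim E=d$, such that the following holds. For each $(g^s,f)\in\mathcal D^s\times Y$, there is a unique $e\in E$ for which the solution of*

$$g_t=Lg+f,\qquad g(0)=g^s+e,$$

*lies in $X$. The map $(g^s,f)\mapsto(g,e)$ is linear and bounded, and it preserves real-valuedness.*

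**Proposition 3.2 (Nonlinear estimates).** *The map $\mathcal N$ is holomorphic from a ball about $0$ in $X$ into $Y$, and $\|\mathcal N(g)\|_Y\lesssim\|g\|_X^2$.*

## 4 Resolvent analysis

We use de Simon's theorem [6] in the following form. Let $A$ generate an analytic semigroup on a Hilbert space $H$. If $f\in L^2(0,t_0;H)$ and $v_0\in(H,D(A))_{1/2,2}$, then the solution of $v_t=Av+f$, $v(0)=v_0$, is bounded in $L^2(0,t_0;D(A))\cap H^1(0,t_0;H)$ by the norms of the data. One may take $t_0=\infty$ if the spectrum of $A$ lies in the open left half-plane.

**Lemma 4.1.** *Let $\varpi=1$, or $\varpi=\omega$ with $\eta\le\eta_0/2$. Then $L$, with domain $H^3_\varpi$, generates an analytic semigroup on $L^2_\varpi$.*

*Proof.* We have

$$r_1=\beta a^2N(aNg)-\beta a^2N(a\theta_*'g)-2R_*g .$$

The operators $K-N$ and $N-|D|$ are bounded on every $H^k$. By Lemma A.1, commuting $N$ with $a$ or conjugating it by $\varpi$ produces errors of order zero. Also $\|\tau_*'\mathcal Ur_1\|_{L^2_\varpi}\lesssim\|r_1\|_{L^2_\omega}\lesssim\|g\|_{H^2_\varpi}$. Hence

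$$\varpi L\varpi^{-1}=-\beta a^3|D|^3+B,\qquad B:H^2\to L^2\text{ bounded}.$$

The first term is self-adjoint and nonpositive on $L^2(a^{-3}ds)$, and $B$ has relative bound zero. ∎

Outward transport creates a gap in the weighted space. Set

$$\mu_0(\eta)=\nu\eta+\inf_{\xi\in\mathbb R}\operatorname{Re}m(\xi-i\eta).$$

The first-order term in the Taylor expansion of $m(\xi-i\eta)$ is imaginary, so $\operatorname{Re}m(\xi-i\eta)\ge m(\xi)-C\eta^2(1+|\xi|)$. It follows that

$$\mu_0(\eta)\ge\nu\eta-C\eta^2.\tag{4.1}$$

Fix $\eta_1\le\eta_0/4$ such that $\mu_0>0$ on $(0,\eta_1]$.

**Proposition 4.2 (Fredholm properties).** *Let $0<\eta\le\eta_1$.*

1. *In the half-plane $\operatorname{Re}\lambda>-\mu_0(\eta)$, the spectrum of $L$ on $L^2_\omega$ consists of isolated eigenvalues of finite algebraic multiplicity.*
2. *The generalized eigenspaces with $\operatorname{Re}\lambda\ge0$ do not depend on $\eta$. The corresponding eigenfunctions lie in $H^3\oplus\operatorname{span}\{\chi_-,\chi_+\}$.*

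*Proof.* (1) On $e^{\pm\eta s}L^2$, the symbol of $\lambda\pm\nu\partial_s+M$ has real part at least $\operatorname{Re}\lambda+\mu_0(\eta)>0$. Apply this to (3.4), and use (3.5) with $2\eta$ in place of $\eta$. We obtain

$$\|g\|_{L^2_\omega}\lesssim\|(\lambda-L)g\|_{L^2_\omega}+\|g\|_{H^3_{\omega^2}} .$$

By Lemma 4.1, the graph norms of $L$ on $L^2_\omega$ and $L^2_{\omega^2}$ are the corresponding $H^3$-norms. Therefore

$$\|g\|_{H^3_\omega}\lesssim\|(\lambda-L)g\|_{L^2_\omega}+\|g\|_{L^2_{\omega^2}} .$$

The embedding $H^3_\omega\subset L^2_{\omega^2}$ is compact, so $\lambda-L$ has closed range and finite-dimensional kernel. It is invertible for large real $\lambda$. Continuity of the index and the analytic Fredholm theorem [12, Chapter IV] give (1).

(2) Let $\operatorname{Re}\lambda\ge0$ and $0<\eta'<\eta$. Suppose that $g\in H^3_\omega$ and $(\lambda-L)g\in L^2_{\omega_{\eta'}}$. By (3.4), $\chi_+g$ is obtained by Fourier inversion along $\operatorname{Im}\xi=-\eta$, after dividing by

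$$\Delta_\lambda(\xi)=\lambda+i\nu\xi+m(\xi).$$

This function has positive real part for $-\eta\le\operatorname{Im}\xi<0$, and it grows like $|\xi|^3$. By (3.5), we may move the contour to $\operatorname{Im}\xi=-\eta'$. The same applies to $\chi_-g$, so $g\in H^3_{\omega_{\eta'}}$. Induction along Jordan chains proves the first claim.

If $g$ is an eigenfunction, the right side of (3.4) lies in $L^2_{1/\omega}$, and we may move the contour to the real axis. The only possible real zero of $\Delta_\lambda$ is $\xi=0$, when $\lambda=0$. This zero is simple because $\nu\neq0$, so it contributes a constant limit at infinity. Thus $\chi_\pm g\in H^3+\mathbb C\chi_\pm$. ∎

By (2.6) and density, $\langle p,Lg\rangle=0$ for all $g\in H^3_\omega$. The hyperplane $\langle p,g\rangle=0$ is therefore invariant, and from now on we restrict $L$ to it. Since $L$ is sectorial, Proposition 4.2 proves the assertions about $d$ in Section 2.2.

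## 5 Linear estimates

We first treat a flat film, in the frame in which it is at rest.

**Lemma 5.1 (Estimates in the wake).** *Let $v_t+Mv=f$ and $v(0)=v_0\in H^{3/2}$. Then*

$$\sup_{t\ge0}(1+t)^\alpha|v(t)|_t+Q(\|Mv\|)\lesssim\|v_0\|_{H^{3/2}}+Q(\|f\|).$$

*If $\alpha=0$, the same holds for $v_0\in H^{3/2}\oplus\operatorname{span}\{\chi_-,\chi_+\}$, with the norm of that space.*

*Proof.* Denote the right side by $A$. Apply the Cauchy–Schwarz inequality on dyadic time intervals and sum. Since $\gamma>0$, this gives $\int_0^t\|f\|\,dt'\lesssim A(1+t)^{\gamma/2}$. Testing the equation with $v$ then yields

$$\|v(t)\|^2+\int_0^t\|M^{1/2}v\|^2dt'\lesssim A^2(1+t)^\gamma .$$

Testing with $(1+t)Mv$ yields

$$\frac d{dt}\big[(1+t)\|M^{1/2}v\|^2\big]+(1+t)\|Mv\|^2\le\|M^{1/2}v\|^2+(1+t)\|f\|^2 .$$

Hence $Q(\|Mv\|)\lesssim A$, and

$$\ell^{1/2}\|v\|+\ell^{-3/2}\|M^{1/2}v\|\lesssim A(1+t)^{-\alpha}.$$

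The remaining terms of $|v|_t$ are bounded using $|\xi|\lesssim\ell+\ell^{-1}m(\xi)^{1/2}$ and $\|v\|_\infty^2\le\|v\|\|v'\|$.

For the last statement, let $b(s,t)=\chi_\pm(\ell s)$. Since $m(\xi)\lesssim\xi^4$, we have

$$|b|_t\lesssim1,\qquad \|b_t\|+\|Mb\|\lesssim\ell^{7/2}.$$

Moreover $Q(\ell^{7/2})<\infty$ when $\alpha=0$. Subtracting multiples of these two functions from $v$ reduces the claim to the first case. ∎

### 5.1 Proof of Theorem 3.1

**Choice of parameters.** By Proposition 4.2, there is $\gamma_0>0$ such that $L$ has no eigenvalue on $L^2_{\omega_{\eta_1}}$ with $-\gamma_0\le\operatorname{Re}\lambda<0$. The same is then true on the smaller spaces with $\eta<\eta_1$. By (4.1), we can choose $\eta$ so small that

$$\mu:=\eta(\nu-\varepsilon/2)<\min\{\gamma_0,\mu_0(\eta)\}.$$

Let $P$ be the spectral projection, of rank $d$, for the eigenvalues with $\operatorname{Re}\lambda\ge0$. The remaining spectrum lies in $\operatorname{Re}\lambda<-\mu$.

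By density, there is a $d$-dimensional space $E\subset C_c^\infty\cap\mathcal D_0$, spanned by real functions, that $P$ maps onto its range. Put $\mathcal D^s=\mathcal D_\alpha\cap\ker P$.

**Weighted estimate.** The function $e^{\mu t}Pg$ is square integrable exactly when

$$Pg(t)=-\int_t^\infty e^{L(t-t')}Pf(t')\,dt' .$$

Evaluating at $t=0$ determines $e$. Young's inequality bounds $Pg$, and de Simon's theorem for $L+\mu$ bounds $(1-P)g$. Thus

$$\|e\|+\|e^{\mu t}g\|_{\mathbb E}\lesssim\|g^s\|_{\mathcal D_\alpha}+\|f\|_Y.\tag{5.1}$$

**Unweighted estimate.** By (3.2) and (3.5), $L\chi_\pm\in L^2$. Lemma 4.1 with $\varpi=1$ therefore shows that $g$, minus a fixed combination of $\chi_\pm$, lies in $L^2_{\rm loc}(H^3)\cap H^1_{\rm loc}(L^2)$. As in (3.4),

$$(\partial_t\pm\nu\partial_s+M)(\chi_\pm g)=\chi_\pm f+h_\pm(g).$$

By (3.5), $Q(\|h_\pm(g)\|)\lesssim\|e^{\mu t}g\|_{\mathbb E}$, which is bounded by (5.1). The norms in Lemma 5.1 are translation invariant, so that lemma applies to $\chi_\pm g$ in the variable $s\mp\nu t$. Adding the two estimates bounds the remaining terms of $\|g\|_X$. ∎

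## 6 Nonlinear estimates

We will use a consequence of Cauchy's estimates. Let $\Phi$ be holomorphic on $|z|\le\varrho$ with values in a Banach space, where $\varrho\ge2$. Then

$$\|\Phi(z)\|\le A|z|\ \text{ on }|z|\le\varrho\quad\Longrightarrow\quad\|\Phi'(0)\|\le A,\quad\|\Phi(1)-\Phi'(0)\|\le2A/\varrho.\tag{6.1}$$

**Lemma 6.1.** *Let $t\ge0$, and let $g\in\mathcal B^3$ be complex-valued with $|g|_t\le\frac12$. Then*

$$\|\mathcal N(g)\|\lesssim|g|_t\big([g]_t+\|g\|_{H^3_\omega}\big),\tag{6.2}$$

$$\|\mathcal N(g)\|_{L^2_\omega}\lesssim|g|_t\|g\|_{H^3_\omega}+\big(\ell^{-1/2}[g]_t+\|g\|_{H^3_\omega}\big)\|g\|_{H^1_\omega}.\tag{6.3}$$

*Proof.* We first bound $r^\flat$, assuming only $|g|_t\le1$. Let $q=Ng$. Then

$$\|g\|_\infty\le1,\qquad\|g'\|\le\ell^{1/2},\qquad\|q\|\lesssim\ell^{3/2}.$$

Compare symbols on the three regions $|\xi|\le\ell$, $\ell\le|\xi|\le1$ and $|\xi|\ge1$. This gives

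$$\|\partial^jg\|\lesssim\ell^{j-4}[g]_t\quad(j=1,2,3),\qquad\|\partial^jq\|\lesssim\ell^{j-2}[g]_t\quad(j=0,1,2).$$

By interpolation,

$$\|q'\|_\infty\lesssim\ell^{-1/2}[g]_t,\qquad\|g''\|_\infty+\|g'\|_\infty^2\lesssim\ell^{-3/2}[g]_t .$$

Now use the identity

$$f_g''=e^{-g}\big(q''-2g'q'+(g'^2-g'')q\big).\tag{6.4}$$

It gives $\|f_g''\|\lesssim[g]_t$. Since $\|f_g\|\lesssim\ell^{-2}[g]_t$, we also get $\|f_g'\|\lesssim\ell^{-1}[g]_t$.

Multiplication by $e^{-2g}$ is bounded on $H^1$, and $\|Nf_g\|_{H^1}\lesssim\|f_g''\|$. Hence $\|r^\flat\|_{H^1}\lesssim[g]_t$. For $|g|_t\le\frac12$, we apply (6.1) to $\Phi(z)=r^\flat(zg)$ with $\varrho=1/|g|_t$, and obtain

$$\|r^\flat\|_{H^1}\lesssim[g]_t,\qquad\|r^\flat-r_1^\flat\|_{H^1}\lesssim|g|_t[g]_t.\tag{6.5}$$

Next we bound the tangential velocity $\mathcal Ur$. We have $\|Tf_g\|\le\|f_g'\|$ and $\|(Tf_g)'\|\le\|f_g''\|$. Since $Nf_g=(Tf_g)'$, integration by parts over any interval $I$ gives

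$$\Big|\int_Ir^\flat\,ds\Big|\lesssim\|Tf_g\|_\infty+\|g'\|\,\|Tf_g\|\lesssim\ell^{-1/2}[g]_t .$$

Lemma A.2 bounds $r^c$ in $H^1\cap L^1$ by $\|g\|_{H^3_\omega}$. Lemma A.1(3) then yields

$$\|\mathcal Ur\|_\infty\lesssim\ell^{-1/2}[g]_t+\|g\|_{H^3_\omega}.\tag{6.6}$$

We can now estimate the three terms of (3.3).

- In the first term, $K(r^\flat-r^\flat_1)$ is bounded in $L^2$ by (6.5). All its other pieces in $L^2$, and the whole term in $L^2_\omega$, are bounded by $|g|_t\|g\|_{H^3_\omega}$. This follows from Lemmas A.1 and A.2, since $\tau_*'$ and $\theta_*'$ are localized.
- For $g_s\,\mathcal Ur$, combine (6.6) with $\|g'\|\le\ell^{1/2}|g|_t$, or with $\|\omega g'\|\lesssim\|g\|_{H^1_\omega}$.
- For the last term and $\varpi\in\{1,\omega\}$, we have $\|\varpi\,rNg\|\lesssim\|r\|_{H^1_\varpi}|g|_t$. Now apply (6.5) and Lemma A.2.

This proves (6.2) and (6.3). ∎

*Proof of Proposition 3.2.* Since $Q((1+t)^{-7/8-\alpha})<\infty$, we have $Q([g]_t)\lesssim\|g\|_X$. Also $Q(\|g\|_{H^3_\omega})\lesssim\|g\|_X$. Thus (6.2) gives $Q(\|\mathcal N(g)\|)\lesssim\|g\|_X^2$.

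Summing over dyadic time intervals, we find

$$\int_0^\infty\ell^{-1}[g]_t^2\,dt\lesssim\sum_{j\ge0}2^{j(\gamma-3/4)}\,Q([g]_t)^2\lesssim\|g\|_X^2 .$$

Together with $\sup_te^{\mu t}\|g\|_{H^1_\omega}\lesssim\|g\|_X$, estimate (6.3) then bounds the weighted part of $\|\mathcal N(g)\|_Y$.

The map $\mathcal N:\mathcal B^3\to L^2$ is holomorphic, and (2.6) extends to complex $g$ by analyticity. Hence $\mathcal N$ takes values in $Y$. It is bounded on a ball of $X$ and holomorphic at almost every fixed time, so it is holomorphic on that ball. ∎

**Lemma 6.2 (Local well-posedness).** *If $\|g_0\|_{\mathcal B^{3/2}}$ is sufficiently small, then $g_t=F(g)$ has a unique solution on $[0,1]$ with $g(0)=g_0$. Its norm in $L^\infty(0,1;\mathcal B^{3/2})\cap L^2(0,1;\mathcal B^3)$ is at most $C\|g_0\|_{\mathcal B^{3/2}}$.*

*Proof.* Let $b$ be a mollification of $g_0$ at unit scale. Then

$$\|g_0-b\|_{H^{3/2}}+\|b\|_{\mathcal B^3}+\|Lb\|\lesssim\|g_0\|_{\mathcal B^{3/2}} .$$

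De Simon's theorem for $g-b$ solves the linear problem in the stated space, for forcing in $L^2(0,1;L^2)$.

By (6.2) with $t=0$, we have $\|\mathcal N(g)\|\lesssim\|g\|_{\mathcal B^{3/2}}\|g\|_{\mathcal B^3}$. Cauchy's estimates show that $\mathcal N$ has a small Lipschitz constant on small balls of the stated space, so the contraction principle applies. Any other solution lies in such a ball on short time intervals, which gives uniqueness. ∎

## 7 Nonlinear stability argument: proof of Theorems 2.1 and 2.3

**Closing the nonlinear iteration.** Let $\mathcal S(g^s,f)\in X$ denote the solution given by Theorem 3.1. By Proposition 3.2 and the analytic implicit function theorem, the equation

$$g=\mathcal S\big(g^s,\mathcal N(g)\big)$$

has a unique small solution for each small $g^s\in\mathcal D^s$. This solution depends analytically on $g^s$, and it is real when $g^s$ is real. Its initial value is $g_0=g^s+e(g^s)$, where $e(g^s)=O(\|g^s\|_{\mathcal D_\alpha}^2)$.

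The graph of $e$ is the manifold in Theorem 2.3(1). Under Hypothesis 2 we have $E=\{0\}$, and the graph is a full neighborhood of $0$. In both cases,

$$\|g\|_X\lesssim E_0.\tag{7.1}$$

This gives a global solution and assertion (2) of Theorem 2.1. Uniqueness follows from Lemma 6.2.

**A posteriori estimates.** By (2.5) and Lemma A.2, $|\psi'|\lesssim\|g\|_{H^3_\omega}$. So (7.1) shows that $\psi$ has a limit $\psi_\infty$, with $|\psi(t)-\psi_\infty|\lesssim E_0e^{-\mu t}$.

Put $\epsilon_t=E_0(1+t)^{-\alpha}$. Reflect $G$ across $\operatorname{Im}w=1$, so that its boundary values are $g\pm iTg$. The Poisson formula then gives

$$|G(w)|\lesssim\|g\|_{\mathcal B^1}\lesssim\epsilon_t,\qquad|G(w)|\lesssim e^{\eta|\operatorname{Re}w|}\|g\|_{H^1_\omega}.$$

Since $G(i)=0$, the integrand in (2.4) is regular at $i$. Integrating from $i$ to $0$ and then along $\mathbb R$, we obtain

$$\big|Z(s,t)-Z^*(s)-ct-\psi_\infty\big|\lesssim\min\big\{E_0e^{\eta|s|-\mu t},\ (1+|s|)\epsilon_t\big\}.\tag{7.2}$$

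The first bound proves assertion (4), with $\mu_1=\mu-\eta(\nu-\varepsilon)>0$.

For $\pm s$ large, $Z_w$ is close to $\mp(1-\Lambda)$. The two ends of $\Gamma(t)$ are therefore graphs over half-lines in $x$. Integrating from the wall gives

$$\operatorname{Im}Z(s,t)=\mp1-\int_0^1\operatorname{Re}Z_w(s+iy,t)\,dy=\operatorname{Im}Z^*(s)+O(\epsilon_t).$$

By (7.2), the point of $\Gamma_*+ct+\psi_\infty$ on the same end and with the same abscissa has a parameter $\tilde s$ with $|\tilde s-s|\lesssim(1+|s|)\epsilon_t$. Since $\operatorname{Im}Z^*_s$ is localized, the two graphs differ by $O(\epsilon_t)$. On bounded intervals of $s$, the curves are $O(\epsilon_t)$-close in $C^1$. This proves assertion (3).

It also shows that $\Gamma(t)$ is a simple curve that stays away from the walls. The map $Z$ is monotone along each wall, so it is injective by the argument principle. This completes assertion (1), and proves Theorems 2.1 and 2.3(1).

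**Instability.** Choose $\sigma>0$ smaller than every positive real part of an eigenvalue. Let $P_u\ne0$ be the spectral projection for $\operatorname{Re}\lambda>\sigma$. Fix a real $\varphi\in C_c^\infty\cap\mathcal D_0$ with $P_u\varphi\ne0$.

Suppose that the solution with datum $\epsilon\varphi$ stays in the ball $\|g\|_{\mathcal B^{3/2}}\le\delta$, where $\delta$ is small. By Lemma 6.2 it is global, and $\|g\|_{L^2(n,n+1;\mathcal B^3)}\lesssim\delta$ for every $n$. In particular, $J:=\|e^{-\sigma t}g\|_{\mathbb E}$ is finite.

Apply (6.3), with its parameter $t$ set to $0$, on each unit time interval. Summing gives

$$\|e^{-\sigma t}\mathcal N(g)\|_{L^2(\mathbb R_+;L^2_\omega)}\lesssim\delta J .$$

Now argue as for (5.1), with $P_u$ and $-\sigma$ in place of $P$ and $\mu$. We find

$$J\lesssim\epsilon+\delta J,\qquad\epsilon\|P_u\varphi\|_{L^2_\omega}\lesssim\delta J .$$

For small $\delta$, these imply $\|P_u\varphi\|_{L^2_\omega}\lesssim\delta$, with a constant independent of $\epsilon$. This is false once $\delta$ is small enough, which proves Theorem 2.3(2). ∎

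## 8 Discussion

**Spectral stability.** It remains to prove Hypothesis 2 on the narrowest branch. By Section 4, this amounts to excluding isolated eigenvalues from a bounded set, for an operator with a gap in its essential spectrum. At fixed $\beta$, the problem may be accessible to validated computation.

**Small surface tension.** Our constants are not uniform as $\beta\to0$. This agrees with the prediction that very small disturbances trigger tip splitting in that limit [2]. We give no estimate of the size of the basin of attraction.

**Two viscous phases.** If the displacing fluid is also viscous, a single conformal map no longer makes the operators explicit. We expect the coupled norms to remain useful there, but that case is not covered here.

## Appendix A Estimates involving the exponential weight

Throughout, $0<\eta\le\eta_0/2$ and $\varpi\in\{1,\omega,1/\omega\}$. Multiplication by a localized function maps $H^k_\omega$ into $H^k_{1/\omega}$.

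**Lemma A.1.**

1. *The operator $\varpi T\varpi^{-1}-T$ maps $L^2$ into $H^k$ for every $k$. If $b$ is smooth and bounded with bounded derivatives, then $[T,b]$ maps $L^2_\varpi$ into $H^k_\varpi$, and so does $K-N$. In particular, $T$ is bounded on $H^k_\varpi$, and $N,K:H^{k+1}_\varpi\to H^k_\varpi$ are bounded.*
2. *The commutator $[M,\chi_\pm]:H^3_\omega\to L^2_{1/\omega}$ is bounded.*
3. *The operator $\mathcal U$ is bounded on $L^2_\omega$, and*
$$\|\mathcal Ur\|_\infty\lesssim\|r\|_{H^1}+\sup_I\Big|\int_Ir\,ds\Big|,$$
*where $I$ ranges over bounded intervals.*

*Proof.* The operator $T$ is convolution with the principal value of $1/(2\sinh(\pi s/2))$. The factors $\varpi(s)/\varpi(s')-1$ and $b(s')-b(s)$ cancel the singularity. The resulting kernels are smooth, and all their derivatives decay exponentially in $|s-s'|$, also after conjugation by $\varpi$.

The symbol of $K-N$ is $2\xi/\sinh2\xi$. Its convolution kernel $k_0$ is smooth and is $O(e^{-|s|})$, together with all its derivatives. Schur's test proves (1).

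The kernel of $[T,\chi_\pm]$ vanishes unless $|s|+|s'|\le|s-s'|+2$. It is therefore $O(e^{-|s|-|s'|})$, together with all its derivatives. Since $M=-\beta a_\infty^3\partial_s^3T$, this gives (2).

Finally,

$$\mathcal Ur=-Tr-\int_0^sk_0*r\,ds'+\text{const},$$

where the constant is fixed by averaging against $p$. Integration from $0$ is bounded on $L^2_\omega$. Also $|\int_0^sk_0*r\,ds'|\le\|k_0\|_{L^1}\sup_I|\int_Ir\,ds|$. This proves (3). ∎

**Lemma A.2.** *Let $g\in\mathcal B^3$ be complex-valued with $\|g\|_{\mathcal B^1}\le1$. Then*

$$\|r^\flat\|_{H^1_\omega}+\|r^c\|_{H^1_{1/\omega}}\lesssim\|g\|_{H^3_\omega}.$$

*The linear parts $r_1^\flat$ and $r_1^c$ obey the same bound for all $g\in H^3_\omega$. If $\|g\|_{\mathcal B^1}\le\frac12$, then*

$$\|r^\flat-r_1^\flat\|_{H^1_\omega}+\|r^c-r_1^c\|_{H^1_{1/\omega}}\lesssim\|g\|_{\mathcal B^1}\|g\|_{H^3_\omega}.$$

*Proof.* With $q=Ng$, we have $\|q\|\lesssim1$. Identity (6.4) gives

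$$\|\omega f_g''\|\lesssim\|\omega q''\|+\|g'\|\,\|\omega q'\|_\infty+\|q\|\big(\|\omega g''\|_\infty+\|\omega g'^2\|_\infty\big).$$

Moreover,

$$\|\omega g'^2\|_\infty\le\|(\omega g'^2)'\|_{L^1}\lesssim\|g'\|\,\|g\|_{H^2_\omega}.$$

Together with $\|\omega f_g\|\lesssim\|\omega q\|$, these bounds give $\|f_g\|_{H^2_\omega}\lesssim\|g\|_{H^3_\omega}$.

Next, $\|\omega g'^2\|\le\|g'\|\,\|\omega g'\|_\infty$ shows that $\|e^{-kg}-1\|_{H^2_\omega}\lesssim\|g\|_{H^2_\omega}$ for $k=1,2$. Multiplication by $e^{-2g}$ is bounded on $H^1_\varpi$, because $\|\varpi g'v\|\le\|g'\|\,\|\varpi v\|_\infty$.

Inserting these bounds into (3.1) and using Lemma A.1(1) proves the first estimate. The others follow from (6.1) with $\varrho=1/\|g\|_{\mathcal B^1}$, and from density for the linear parts. ∎

## References

[1] M. Avery, P. Carter, B. de Rijk. Selection of pushed pattern-forming fronts in the FitzHugh–Nagumo system. arXiv:2603.24851, 2026.

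[2] D. Bensimon. Stability of viscous fingering. *Phys. Rev. A* 33, 1986.

[3] D. Bensimon, L. P. Kadanoff, S. Liang, B. I. Shraiman, C. Tang. Viscous flows in two dimensions. *Rev. Mod. Phys.* 58, 1986.

[4] R. Combescot, T. Dombre, V. Hakim, Y. Pomeau, A. Pumir. Shape selection of Saffman–Taylor fingers. *Phys. Rev. Lett.* 56, 1986.

[5] P. Constantin, M. Pugh. Global solutions for small data to the Hele-Shaw problem. *Nonlinearity* 6, 1993.

[6] L. de Simon. Un'applicazione della teoria degli integrali singolari allo studio delle equazioni differenziali lineari astratte del primo ordine. *Rend. Sem. Mat. Univ. Padova* 34, 1964.

[7] J. Escher, G. Simonett. Classical solutions for Hele-Shaw models with surface tension. *Adv. Differential Equations* 2, 1997.

[8] F. Gancedo, E. García-Juárez, N. Patel, R. M. Strain. Global regularity for gravity unstable Muskat bubbles. *Mem. Amer. Math. Soc.* 292, 2023.

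[9] A. Ghazaryan, B. Sandstede. Nonlinear convective instability of Turing-unstable fronts near onset: a case study. *SIAM J. Appl. Dyn. Syst.* 6, 2007.

[10] B. Gustafsson, A. Vasil'ev. *Conformal and Potential Analysis in Hele-Shaw Cells*. Birkhäuser, 2006.

[11] D. C. Hong, J. S. Langer. Analytic theory of the selection mechanism in the Saffman–Taylor problem. *Phys. Rev. Lett.* 56, 1986.

[12] T. Kato. *Perturbation Theory for Linear Operators*. Springer, 1995.

[13] D. A. Kessler, H. Levine. Discrete set selection of Saffman–Taylor fingers. *Phys. Fluids* 30, 1987.

[14] J. W. McLean, P. G. Saffman. The effect of surface tension on the shape of fingers in a Hele Shaw cell. *J. Fluid Mech.* 102, 1981.

[15] H. Q. Nguyen, I. Tice. Traveling wave solutions to the one-phase Muskat problem: existence and stability. *Arch. Ration. Mech. Anal.* 248, 2024.

[16] R. L. Pego, M. I. Weinstein. Asymptotic stability of solitary waves. *Comm. Math. Phys.* 164, 1994.

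[17] P. G. Saffman, G. I. Taylor. The penetration of a fluid into a porous medium or Hele-Shaw cell containing a more viscous liquid. *Proc. Roy. Soc. London A* 245, 1958.

[18] B. I. Shraiman. Velocity selection and the Saffman–Taylor problem. *Phys. Rev. Lett.* 56, 1986.

[19] S. Tanveer. Analytic theory for the linear stability of the Saffman–Taylor finger. *Phys. Fluids* 30, 1987.

[20] J.-M. Vanden-Broeck. Fingers in a Hele-Shaw cell with surface tension. *Phys. Fluids* 26, 1983.

[21] X. Xie, S. Tanveer. Rigorous results in steady finger selection in viscous fingering. *Arch. Ration. Mech. Anal.* 166, 2003.

[22] J. Ye, S. Tanveer. Global existence for a translating near-circular Hele-Shaw bubble with surface tension. *SIAM J. Math. Anal.* 43, 2011.

[23] Ya. B. Zel'dovich, A. G. Istratov, N. I. Kidin, V. B. Librovich. Flame propagation in tubes: hydrodynamics and stability. *Combust. Sci. Technol.* 24, 1980.
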